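\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Optimal Beckner-Sobolev inequalities on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the optimal constants in the Beckner-Sobolev inequalities on compact K\"ahler manifolds with a positive Ricci lower bound. Complex projective space is extremal for every exponent, including the logarithmic one, and outside the Poincar\'e case it is the only extremal manifold. The proof rests on a symmetrization that preserves the first two moments of a function instead of its distribution.
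\end{abstract}

\maketitle

\section{Introduction}

On a compact connected Riemannian manifold $(M^n,g)$ with $n\geq3$, the Poincar\'e, log-Sobolev and Sobolev inequalities belong to a single family. Throughout the paper, integrals and norms refer to the volume measure divided by $\Vol(M)$. For $1\leq p\leq\frac{2n}{n-2}$ put
\begin{equation*}
\E_p(\phi)=\frac{\|\phi\|_p^2-\|\phi\|_2^2}{p-2}\quad(p\neq2),\qquad
\E_2(\phi)=\frac12\int_M\phi^2\ln\frac{\phi^2}{\|\phi\|_2^2},
\end{equation*}
and let $\Lambda_p(M)$ be the largest constant such that
\begin{equation}\label{BS}
\Lambda_p(M)\,\E_p(\phi)\leq\int_M|\nabla\phi|^2\qquad\text{for all }\phi\in H^1(M).
\end{equation}
If $\Ric\geq\rho>0$, then $\Lambda_p(M)\geq\frac{n\rho}{n-1}$, with equality on the round sphere \cite{I,VV,Be}.

On a K\"ahler manifold the first eigenvalue $\Lambda_1(M)$ is at least $2\rho$, so one expects better constants for the other exponents too. From now on, $M$ denotes a compact connected K\"ahler manifold of complex dimension $m\geq2$, and $p^*=\frac{2m}{m-1}$. The best earlier estimate in terms of $m$ and $\rho$ that we know of is the following.

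\begin{theorem}[\cite{BM,CWW}]\label{old}
If $\Ric\geq\rho>0$ on $M$ and $1<p\leq p^*$, then $\Lambda_p(M)\geq2\rho/A_{m,p}$, where
\begin{equation*}
A_{m,p}=\frac{2m+p+1-2\sqrt{(m+1)(2m-(m-1)p)}}{m(p-1)}.
\end{equation*}
\end{theorem}

Baudoin and Munteanu \cite{BM} proved this for $p>2$, together with a weaker bound for $p\leq2$. The extension to $p\leq2$ is due to Chakraborty, Wang and Wu \cite{CWW}. That paper and \cite{C} also give better bounds when the first eigenvalue is large.

Here we find the optimal lower bound for the whole range of exponents. It is the value of a variational problem in one variable. Equip $[0,1]$ with the probability measure $mx^{m-1}dx$, define $\E_p$ with respect to this measure, and set
\begin{equation*}
\lambda_{m,p}=\inf\left\{\frac{1}{\E_p(h)}\int_0^1x(1-x)h'(x)^2\,mx^{m-1}dx\ :\ h\in C^\infty[0,1]\text{ nonconstant}\right\}.
\end{equation*}
We give $\CP^m$ the Fubini-Study metric with $\Ric=\rho$. Our main theorem reads as follows.

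\begin{theorem}\label{main}
If $\Ric\geq\rho>0$ on $M$, then for every $1\leq p\leq p^*$,
\begin{equation}\label{mainineq}
\Lambda_p(M)\geq\Lambda_p(\CP^m)=\frac{2\rho}{m+1}\,\lambda_{m,p}.
\end{equation}
If equality holds for one exponent $p>1$, then $M$ is biholomorphically isometric to $\CP^m$.
\end{theorem}

There is no rigidity for $p=1$, as the K\"ahler-Einstein metric on $\CP^1\times\CP^{m-1}$ shows. We do not give a closed formula for $\lambda_{m,p}$, but the next result shows that Theorem \ref{main} is strictly stronger than Theorem \ref{old} in every dimension and for every exponent.

\begin{proposition}\label{strict}
For all $m\geq2$ and $1<p\leq p^*$,
\begin{equation*}
\frac{2\rho}{A_{m,p}}<\Lambda_p(\CP^m)<2\rho.
\end{equation*}
\end{proposition}

The lower bound includes $p=p^*$, where \cite{BM} asserts that no improvement is possible. The argument given there computes the Yamabe constant, which does not by itself determine the best constant in \eqref{BS}. The upper bound shows that the estimate $\Lambda_p(M)\geq2\rho$ conjectured in \cite{C,CWW} fails for each $p>1$. It comes from a third moment obstruction that is classical for $p=2$, see \cite{R,SC}.

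In the Riemannian case one can compare $M$ with the sphere by equimeasurable rearrangement \cite{I}. This does not work with $\CP^m$ as the model. Indeed, there is only one radially decreasing first eigenfunction on $\CP^m$ up to scale, and it is not equimeasurable with its negative. We prove Theorem \ref{main} through the following substitute.

\begin{theorem}\label{sym}
Assume $\Ric\geq\rho>0$ on $M$. For every $\phi\in H^1(M)$ there is $h\in H^1(\CP^m)$, a nonincreasing function of the distance from a point, such that
\begin{equation*}
\int_{\CP^m}h=\int_M\phi,\qquad\int_{\CP^m}h^2=\int_M\phi^2,\qquad\int_{\CP^m}|\nabla h|^2\leq\int_M|\nabla\phi|^2,
\end{equation*}
and
\begin{equation}\label{order}
\int_{\CP^m}(h-t)_+^2\geq\int_M(\phi-t)_+^2\qquad\text{for all }t\in\mathbb R.
\end{equation}
\end{theorem}

The geometry enters the proof of Theorem \ref{sym} only through an explicit inequality of Saint-Venant type. We write $|\Omega|$ for the normalized measure of a set $\Omega$.

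\begin{theorem}\label{SV}
Assume $\Ric\geq\rho>0$ on $M$, and let $0<v\leq1$. If $\phi\in H^1(M)$ is nonnegative and $|\{\phi>0\}|\leq v$, then
\begin{equation*}
\frac1{2\rho}\int_M|\nabla\phi|^2\geq\int_M\phi^2+\frac{m-(m+1)v^{1/m}}{v^{1+1/m}}\left(\int_M\phi\right)^2.
\end{equation*}
For each $v$, equality is attained on $\CP^m$ by a nonzero function supported in a geodesic ball.
\end{theorem}

Section \ref{Ineq} derives a boundary gradient estimate from the two K\"ahler Bochner formulas. In Section \ref{SVsec} we apply it to the solution of a free boundary problem and obtain Theorem \ref{SV}. Theorem \ref{sym} is proved in Section \ref{Symsec}, and Theorem \ref{main} and Proposition \ref{strict} in Section \ref{BSsec}.

\section{A boundary estimate for K\"ahler manifolds\label{Ineq}}

We begin with conventions. After scaling the metric we may, and always will, assume
\begin{equation*}
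2\rho=\kappa:=m+1.
\end{equation*}
Given an orthonormal frame with $e_{2j}=Je_{2j-1}$, subscripts $j$ and $\bar j$ denote covariant derivatives along $e_{2j-1}-\sqrt{-1}e_{2j}$ and its conjugate. With repeated indices summed,
\begin{equation*}
\Delta u=u_{j\bar j},\qquad\langle\nabla u,\nabla f\rangle=\mathrm{Re}(u_jf_{\bar j}),\qquad2|\nabla^2u|^2=|u_{ij}|^2+|u_{i\bar j}|^2.
\end{equation*}
On $\CP^m$, fix a point $o$ and let $x=\sin^2(d(o,\cdot)/2)$. This function has distribution $mx^{m-1}dx$ on $[0,1]$ and satisfies
\begin{equation}\label{model}
|\nabla x|^2=x(1-x),\quad\Delta x=m-\kappa x,\quad x_{ij}=0,\quad x_{i\bar j}=(1-x)\delta_{ij}-\frac{x_ix_{\bar j}}{1-x}.
\end{equation}

For a smooth function $u$ on an open subset of $M$, set
\begin{equation*}
w=|\nabla u|^2,\qquad\mathcal A=u_{i\bar j}u_{\bar i}u_j,\qquad\mathcal B=\mathrm{Re}(u_{ij}u_{\bar i}u_{\bar j}),
\end{equation*}
and define real vector fields $X,Y$ by
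\begin{equation*}
\langle X,\nabla f\rangle=\mathrm{Re}(u_{ij}u_{\bar i}f_{\bar j}),\qquad
\langle Y,\nabla f\rangle=\mathrm{Re}(u_{j\bar i}u_if_{\bar j})-\Delta u\,\langle\nabla u,\nabla f\rangle.
\end{equation*}
Then $\langle X,\nabla u\rangle=\mathcal B$, $\langle Y,\nabla u\rangle=\mathcal A-w\Delta u$ and $\nabla w=X+Y+\Delta u\,\nabla u$. We have
\begin{align}
\dv Y&=|u_{i\bar j}|^2-(\Delta u)^2,\label{divY}\\
\dv X&=|u_{ij}|^2+\langle\nabla\Delta u,\nabla u\rangle+2\Ric(\nabla u,\nabla u).\label{divX}
\end{align}
Indeed, \eqref{divY} follows from the K\"ahler identity $u_{j\bar i\bar j}=u_{j\bar j\bar i}$, and \eqref{divX} then follows from the usual Bochner formula for $\Delta w$. Integrating \eqref{divX} for an eigenfunction gives the bound $\kappa$ for the first eigenvalue, that is,
\begin{equation}\label{poincare}
\D(\phi):=\int_M|\nabla\phi|^2-\kappa\int_M\phi^2\geq-\kappa\left(\int_M\phi\right)^2.
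\end{equation}

Suppose now that $-\Delta u=F(u)$, and let $\alpha\geq0$, $\beta$, $\gamma$ be functions of $u$. The formulas above give
\begin{align}\label{general}
\dv(\alpha X+\beta Y+\gamma w\nabla u)\geq{}&\alpha\left(|u_{ij}|^2+(\kappa-F')w\right)+\beta\left(|u_{i\bar j}|^2-F^2\right)\\
&+(\alpha'+\gamma)\mathcal B+(\beta'+\gamma)\mathcal A+(\beta'-\gamma)Fw+\gamma'w^2.\notag
\end{align}
With powers of $u$ as weights, this is the method of \cite{BM,CWW}. We apply it to a linear equation, with weights chosen so that nothing is lost on geodesic balls of $\CP^m$. The outcome is a K\"ahler analogue of Weinberger's estimate \cite{W} for the Euclidean torsion function.

\begin{lemma}\label{boundary}
Let $\Omega\subset M$ be open with nonempty smooth boundary. Let $u\in C^\infty(\overline\Omega)$ be positive in $\Omega$, with $u=0$ and $\nabla u\neq0$ on $\partial\Omega$. Suppose that $-\Delta u=\kappa u+k$ for some $k\in\mathbb R$, and put $\tau=\frac{\kappa}{|\Omega|}\int_\Omega u$. Then
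\begin{equation*}
\max_{\partial\Omega}|\nabla u|^2\geq\frac{\tau(k+\tau)}{m}.
\end{equation*}
\end{lemma}

\begin{proof}
Set $a=(k+\tau)/m$. By the divergence theorem,
\begin{equation}\label{flux}
\int_{\partial\Omega}|\nabla u|=ma|\Omega|,
\end{equation}
so $a>0$. Let $\psi=u+a$, $F=\kappa u+k$, and $V=\alpha X+\beta Y+\gamma w\nabla u$, where
\begin{equation*}
\alpha=\frac1a-\frac1\psi,\qquad\beta=\frac u{\psi^2},\qquad\gamma=-\frac1{\psi^2}.
\end{equation*}
Then $\alpha'+\gamma=0$, $\beta'+\gamma=-2\beta/\psi$ and $\beta'-\gamma=2a/\psi^3$. Writing $y=w/\psi$, we get from \eqref{general}
\begin{equation*}
\psi^2\dv V\geq u\left(|u_{i\bar j}|^2-\frac{2\mathcal A}\psi-F^2\right)+2aFy+2\psi y^2.
\end{equation*}
The Cauchy-Schwarz inequality gives
\begin{equation*}
|u_{i\bar j}|^2-\frac{2\mathcal A}\psi+y^2=\left|u_{i\bar j}-\frac{u_iu_{\bar j}}\psi\right|^2\geq\frac{(F+y)^2}m.
\end{equation*}
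Therefore
\begin{equation*}
\psi^2\dv V\geq R(y):=u\left(\frac{(F+y)^2}m-y^2-F^2\right)+2aFy+2\psi y^2.
\end{equation*}
The quadratic $R$ has leading coefficient $2\psi-\frac{m-1}mu>0$, so it lies above its tangent at $y_0=\tau-u$. Using $F+y_0=m\psi$, we compute
\begin{equation*}
R(y_0)=m\psi^2(2\tau-\kappa u),\qquad R'(y_0)=2\psi(ma+\tau),\qquad\frac{y-y_0}\psi=-\Delta\ln\psi-m.
\end{equation*}
Consequently,
\begin{equation}\label{pointwise}
\dv V\geq m(2\tau-\kappa u)-2(ma+\tau)(\Delta\ln\psi+m).
\end{equation}
By \eqref{flux}, $\int_\Omega\Delta\ln\psi=-m|\Omega|$, so the last term integrates to zero. Since $\alpha=\beta=0$ on $\partial\Omega$, integration of \eqref{pointwise} yields $a^{-2}\int_{\partial\Omega}|\nabla u|^3\geq m\tau|\Omega|$. In view of \eqref{flux}, this says that
\begin{equation*}
\int_{\partial\Omega}|\nabla u|^3\geq a\tau\int_{\partial\Omega}|\nabla u|,
\end{equation*}
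and the lemma follows.
\end{proof}

\section{A Saint-Venant type inequality\label{SVsec}}

For $0<v\leq1$ define
\begin{equation*}
C(v)=\inf\left\{\D(\phi):\ \phi\in H^1(M),\ \phi\geq0,\ \int_M\phi=1,\ |\{\phi>0\}|\leq v\right\}.
\end{equation*}
A minimizer should solve a free boundary problem of Alt-Caffarelli type \cite{AC}, with $|\nabla u|^2=-C'(v)$ on the boundary of its support. Lemma \ref{boundary} then becomes a differential inequality for $C$, which can be integrated from $v=1$. A similar scheme is familiar for the isoperimetric profile \cite{BP}. To carry it out without any regularity of $C$ or of the free boundary, we use a barrier, a singular perturbation as in \cite{BCN}, and a gradient bound in the style of Modica \cite{Mo}.

\begin{proof}[Proof of Theorem \ref{SV}]
We must show that
\begin{equation}\label{Cbound}
C(v)\geq\kappa(m-\kappa v^{1/m})v^{-\kappa/m}.
\end{equation}
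By \eqref{poincare}, $C\geq-\kappa$. The infimum is unchanged if we require $|\{\phi>0\}|=v$: add to $\phi$ a small multiple of $(R-d(q,\cdot))_+$, for a point $q$ and a suitable radius $R$, and renormalize. Below, $c$ denotes positive constants that may depend on $M$. Interpolation gives
\begin{equation}\label{coercive}
\|\phi\|_{H^1}^2\leq c\left(\D(\phi)+c\|\phi\|_1^2\right).
\end{equation}
Every competitor for $C(v)$ satisfies $1\leq v^{\kappa/m}\|\phi\|_{p^*}^2$ by H\"older's inequality. So the Sobolev embedding and \eqref{coercive} imply
\begin{equation}\label{blowup}
C(v)\geq c^{-1}v^{-\kappa/m}-c.
\end{equation}

\emph{Step 1: the barrier.} Fix $1<\theta<\kappa/m$. The functions
\begin{equation*}
\Gamma_b(v)=bv^{-\theta}-\frac{\theta\kappa}{(\theta-1)v}\qquad\text{satisfy}\qquad-\Gamma_b'=\frac\theta v\left(\Gamma_b+\frac\kappa v\right).
\end{equation*}
Note that $\Gamma_0\leq C$, and let $b$ be the largest number for which $\Gamma_b\leq C$ on $(0,1]$. We claim that $\Gamma_b(1)\geq-\kappa$, that is, $b\geq\kappa/(\theta-1)$. Letting $\theta\to\kappa/m$ then gives \eqref{Cbound}.

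Suppose instead that $\Gamma_b(1)<-\kappa$. By \eqref{blowup}, $v^\theta(C-\Gamma_b)\to\infty$ as $v\to0$. Thus there is $v_1\in(0,1)$ such that $C-\Gamma_b\geq1$ on $(0,v_1]$, while $\inf_{(v_1,1]}(C-\Gamma_b)=0$. Interpolating between $\Gamma_b$ and $-\kappa-1$ with a cutoff function, we obtain $\Gamma\in C^1[0,1]$ with
\begin{equation*}
\Gamma=\Gamma_b\ \text{ on }[v_1,1],\qquad\Gamma\leq C-1\ \text{ on }(0,v_1].
\end{equation*}

\emph{Step 2: a regularized problem.} Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$, $\chi>0$ on $(0,\infty)$ and $\chi=1$ on $[1,\infty)$. Put $\Pi(t)=\int_0^{-t}\chi$. Then $\Pi$ vanishes for $t\geq0$, is positive for $t<0$, and satisfies $\Pi(t)\geq-t-1$. For $0<\ep<\frac12$ consider
\begin{equation*}
\mathcal F_\ep(\phi)=\D(\phi)-\Gamma\left(\int_M\chi(\phi/\ep)\right)+\frac2\ep\int_M\Pi(\phi)
\end{equation*}
on the set of all $\phi\in H^1(M)$ with $\int_M\phi=1$. By \eqref{poincare}, an upper bound for $\mathcal F_\ep(\phi)$ gives $\int_M\Pi(\phi)\leq c\ep$. It therefore bounds $\|\phi\|_1$, and by \eqref{coercive} also $\|\phi\|_{H^1}$, independently of $\ep$. So a minimizer $u_\ep$ exists. Comparison with fixed nonnegative functions shows that
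\begin{equation}\label{limsup}
\limsup_{\ep\to0}\mathcal F_\ep(u_\ep)\leq\inf(C-\Gamma)=0.
\end{equation}
Let $v_\ep=\int_M\chi(u_\ep/\ep)$ and $L_\ep=-\Gamma'(v_\ep)$. The Euler-Lagrange equation is $\Delta u_\ep=G_\ep(u_\ep)$, where
\begin{equation*}
G_\ep(t)=-\kappa t-k_\ep+\frac{L_\ep}{2\ep}\chi'(t/\ep)-\frac1\ep\chi(-t)
\end{equation*}
and $k_\ep$ is a Lagrange multiplier. As $G_\ep$ is smooth and Lipschitz, $u_\ep$ is smooth.

Along a sequence $\ep\to0$ we have $v_\ep\to v$, and $u_\ep\to u$ weakly in $H^1$, strongly in $L^2$ and almost everywhere. Then $u\geq0$, $\int_Mu=1$, and $|\{u>0\}|\leq v$ by Fatou's lemma. From \eqref{limsup},
\begin{equation*}
C(v)\leq\D(u)\leq\Gamma(v)\leq C(v).
\end{equation*}
All these numbers are equal. In particular $v>v_1$, and $v<1$ because $\Gamma(1)<-\kappa$. Hence
\begin{equation}\label{L}
L_\ep\to L:=\frac\theta v\left(\D(u)+\frac\kappa v\right)>0.
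\end{equation}
We may assume that $L_\ep>0$.

\emph{Step 3: a gradient bound.} Test the equation with $(u_\ep-\frac12)_+$, whose integral is at least $\frac12$. This shows that $k_\ep$ is bounded, and we may assume $k_\ep\to k$. Both $f=(u_\ep-\frac12)_+$ and $f=(u_\ep)_-$ satisfy $-\Delta f\leq\kappa f+c$ weakly, so $u_\ep$ is uniformly bounded by Moser iteration. Let $\mu_\ep=\min u_\ep$. If $\mu_\ep<0$, the inequality $G_\ep(\mu_\ep)\geq0$ gives $\chi(-\mu_\ep)\leq c\ep$. Since $\chi$ is monotone, there is a constant $N$, independent of $\ep$, such that
\begin{equation*}
\left|G_\ep(t)-\frac{L_\ep}{2\ep}\chi'(t/\ep)\right|\leq N-1\qquad\text{on the range of }u_\ep.
\end{equation*}
In particular $G_\ep+N\geq1$ there. Put $\Xi(t)=2\int_{\mu_\ep}^t(G_\ep+N)$, and suppose that $|\nabla u_\ep|^2-\Xi(u_\ep)$ has a positive maximum. At the maximum point $\nabla u_\ep\neq0$ is an eigenvector of $\nabla^2u_\ep$ with eigenvalue $G_\ep+N$. The Bochner formula gives at that point
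\begin{equation*}
0\geq\Delta\left(|\nabla u_\ep|^2-\Xi(u_\ep)\right)\geq2|\nabla^2u_\ep|^2-2(G_\ep+N)G_\ep\geq2N(G_\ep+N)>0,
\end{equation*}
which is absurd. Thus
\begin{equation}\label{gradient}
|\nabla u_\ep|^2\leq\Xi(u_\ep)\leq L_\ep+4N(u_\ep-\mu_\ep).
\end{equation}

\emph{Step 4: the contradiction.} By \eqref{gradient}, $u_\ep\to u$ uniformly and $u$ is Lipschitz. Since $v<1$, we have $\mu_\ep\to\min u=0$. On a compact subset of $\{u>0\}$ the equation eventually reads $-\Delta u_\ep=\kappa u_\ep+k_\ep$, so the convergence is locally smooth in $\{u>0\}$. We obtain
\begin{equation*}
-\Delta u=\kappa u+k,\qquad|\nabla u|^2\leq L+4Nu\qquad\text{in }\{u>0\}.
\end{equation*}
Testing with $(u-t)_+$ and letting $t\downarrow0$ shows that $k=\D(u)$. Now apply Lemma \ref{boundary} to $u-t$ on $\{u>t\}$, and let $t\downarrow0$ through regular values. With $\tau=\kappa/|\{u>0\}|\geq\kappa/v$, we find
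\begin{equation*}
L\geq\frac{\tau(k+\tau)}m\geq\frac\kappa{mv}\left(\D(u)+\frac\kappa v\right).
\end{equation*}
This contradicts \eqref{L}, because $\theta<\kappa/m$. So \eqref{Cbound} holds.

Finally, let $\phi=(v^{1/m}-x)_+$ on $\CP^m$. Then $\int\phi=v^{\kappa/m}/\kappa$, and by \eqref{model} we have $-\Delta\phi-\kappa\phi=m-\kappa v^{1/m}$ where $\phi>0$. Hence $\phi$ gives equality.
\end{proof}

\section{Symmetrization\label{Symsec}}

In this section radial functions on $\CP^m$ are regarded as functions of $v=x^m\in(0,1)$, so that the normalized volume becomes Lebesgue measure. Integrals with no domain indicated are over $(0,1)$. Set
\begin{equation*}
P(v)=v(1-v^{1/m}),\qquad r(v)=-\frac{P''}{\kappa P}=\frac{v^{1/m}}{m^2v^2(1-v^{1/m})}.
\end{equation*}
By \eqref{model}, $|\nabla v|^2=1/r$, and $P'=1-\frac\kappa mx$ is a first eigenfunction. For $Q\in H_0^1(0,1)$ let
\begin{equation*}
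TQ=\frac{P'}PQ-Q'.
\end{equation*}
Integration by parts gives
\begin{equation}\label{hardy}
\int(TQ)^2=\int(Q')^2-\kappa\int rQ^2
\end{equation}
for compactly supported $Q$. By Hardy's inequality each term is continuous on $H_0^1(0,1)$, so \eqref{hardy} holds on this whole space. We will also use repeatedly that
\begin{equation}\label{monotone}
\int Q'U\geq0\qquad\text{if }0\leq Q\in H_0^1(0,1)\text{ and }U\in L^2(0,1)\text{ is nonincreasing}.
\end{equation}
The first lemma converts Theorem \ref{SV} into a lower bound for the energy of an arbitrary function.

\begin{lemma}\label{dual}
Let $\phi\in H^1(M)$, and let $U$ be the nonincreasing function on $(0,1)$ equimeasurable with $\phi$. For every $Q\in H_0^1(0,1)$,
\begin{equation}\label{dualineq}
\kappa\int_M|\nabla\phi|^2\geq2\kappa\int Q'U-\int(Q')^2+\int(TQ)_+^2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{hardy}, the right side equals $2\kappa\int Q'U-\kappa\int rQ^2-\int(TQ)_-^2$. By \eqref{monotone}, it does not decrease when $Q$ is replaced by $Q_+$. Moreover, both sides are continuous in $Q$ and $\phi$, since rearrangement is a contraction in $L^2$. So we may assume that $0\leq Q\in C_c^\infty(0,1)$ and that $\phi$ is a Morse function.

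Then $U$ is continuous and strictly decreasing on $[0,1]$, and smooth off a finite set. In particular it is absolutely continuous. The function
\begin{equation*}
\ell(v)=-\int_{\{\phi>U(v)\}}\Delta\phi
\end{equation*}
is continuous, and equals $\int_{\{\phi=U(v)\}}|\nabla\phi|$ when $U(v)$ is a regular value. It is positive on $(0,1)$, since each intermediate level set contains regular points. Also $\ell(v)\geq cv$ near $0$, since $\Delta\phi<0$ at the maximum points. Put $\hat r=-U'/\ell$. The coarea formula gives
\begin{equation}\label{coarea}
\int_M|\nabla\zeta(\phi)|^2=\int\zeta'(U)^2\,\hat r\ell^2
\end{equation}
for Lipschitz $\zeta$. As $v\hat r$ is integrable on compact subsets of $[0,1)$, the Volterra equation $\hat P(v)=v-\kappa\int_0^v(v-s)\hat r(s)\hat P(s)\,ds$ has a solution $\hat P\in C^1[0,1)$. It satisfies
\begin{equation*}
\hat P''=-\kappa\hat r\hat P,\qquad\hat P(0)=0,\qquad\hat P'(0)=1.
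\end{equation*}

Fix $v\in(0,1)$ such that $\hat P>0$ on $(0,v)$. Define $\zeta$ by $\zeta(U(s))=\hat P'(s)-\hat P'(v)$ for $s\leq v$, and $\zeta(U(s))=0$ for $s\geq v$. For $s<v$ we have $\zeta'(U(s))=\kappa\hat P(s)/\ell(s)$, which is positive and bounded. So $f=\zeta(\phi)$ is Lipschitz and nonnegative, and $|\{f>0\}|=v$. Using \eqref{coarea}, we find
\begin{align*}
\int_Mf&=\hat P(v)-v\hat P'(v),\\
\int_Mf^2&=\int_0^v(\hat P')^2-2\hat P(v)\hat P'(v)+v\hat P'(v)^2,\\
\int_M|\nabla f|^2&=\kappa^2\int_0^v\hat r\hat P^2=\kappa\int_0^v(\hat P')^2-\kappa\hat P(v)\hat P'(v).
\end{align*}
Hence $\D(f)=\kappa\hat P'(v)\int_Mf$. The right side of \eqref{Cbound} equals $\kappa P'/(P-vP')$, where $P-vP'=v^{\kappa/m}/m$. Therefore Theorem \ref{SV} gives $\hat P'(P-vP')\geq P'(\hat P-v\hat P')$ at $v$, that is,
\begin{equation*}
\hat P'P\geq P'\hat P.
\end{equation*}
Thus $\hat P/P$, which tends to $1$ at $0$, is nondecreasing as long as $\hat P$ stays positive. It follows that $\hat P>0$ and $\hat P'/\hat P\geq P'/P$ on all of $(0,1)$.

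Since $Q\geq0$, the computation that gave \eqref{hardy} now yields
\begin{equation*}
\int(Q')^2-\kappa\int\hat rQ^2=\int\left(\frac{\hat P'}{\hat P}Q-Q'\right)^2\geq\int(TQ)_+^2.
\end{equation*}
On the other hand, by \eqref{coarea},
\begin{equation*}
\int_M|\nabla\phi|^2=\int\hat r\ell^2\geq2\int\hat r\ell Q-\int\hat rQ^2=2\int Q'U-\int\hat rQ^2.
\end{equation*}
The last two inequalities imply \eqref{dualineq}.
\end{proof}

Let $L_0^2$ be the space of functions of mean zero in $L^2(0,1)$, and write $S_f(v)=\int_0^vf$ for $f\in L_0^2$. Let $\mathcal H\subset L_0^2$ be the space of radial $H^1$ functions of mean zero on $\CP^m$, with norm $\|\nabla h\|_2$. The map
\begin{equation*}
h\mapsto Q_h=-h'/r
\end{equation*}
is an isometry of $\mathcal H$ onto $L^2(r\,dv)$, because its range is closed and contains $C_c^\infty(0,1)$. By integration by parts and density,
\begin{equation}\label{pairing}
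\int fh=\int rS_fQ_h\qquad\text{for }f\in L_0^2,\ h\in\mathcal H.
\end{equation}
We use the notation $\D$ on $\CP^m$ as well, so $\D(h)=\int rQ_h^2-\kappa\int h^2$. Decompose $h=c(h)P'+h^\perp$ orthogonally. The radial eigenfunctions of $\CP^m$ are Jacobi polynomials in $x$, with eigenvalues $j(j+m)$. Hence
\begin{equation}\label{gap}
\D(h)=\D(h^\perp)\geq\tfrac12\|\nabla h^\perp\|_2^2.
\end{equation}
If $h$ is nonincreasing, then $c(h)\geq0$ by \eqref{monotone}.

It is enough to prove Theorem \ref{sym} for functions of mean zero. Fix such a $\phi$, with rearrangement $U$, and define
\begin{equation*}
\mathcal C=\{h\in\mathcal H:\ h\text{ is nonincreasing and }\D(h)\leq\D(\phi)\}.
\end{equation*}
This is a closed convex subset of $L_0^2$, and it contains all nonnegative multiples of $P'$ by \eqref{poincare}. By \eqref{gap} and Rellich's theorem, a sequence in $\mathcal C$ along which $c(h)$ is bounded has a subsequence converging in $L^2$.

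\begin{lemma}\label{valley}
Let $0<\sigma<1$, and let $e\in L_0^2$ be nonincreasing on $(0,\sigma)$ and nondecreasing on $(\sigma,1)$. Then
\begin{equation*}
\int eU\leq\sup_{h\in\mathcal C}\int eh.
\end{equation*}
\end{lemma}

\begin{proof}
If $\int eP'>0$, the supremum is infinite. Otherwise, add to $e$ a small positive multiple of $\mathbf 1_{(\sigma,1)}-(1-\sigma)$. This preserves the hypothesis, does not increase the supremum, and strictly decreases $\int eP'$. So we may assume that $\int eP'<0$.

By \eqref{gap}, the convex functional $\D(h)-2\int eh$ is then coercive on the cone of nonincreasing elements of $\mathcal H$. Let $h$ be a minimizer on this cone, and put $Z=\kappa S_h+S_e\in H_0^1(0,1)$. By \eqref{pairing}, the first variation reads
\begin{equation*}
\int r(Q_h-Z)(Q-Q_h)\geq0\qquad\text{for all }0\leq Q\in L^2(r\,dv).
\end{equation*}
Therefore
\begin{equation}\label{EL1}
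Q_h=Z_+\in H_0^1(0,1),\qquad\D(h)=\int eh.
\end{equation}

We claim that $TQ_h\geq0$, which means that $h$ is a convex function of $x$. Let
\begin{equation*}
W=PZ'-P'Z=P^2(Z/P)'=-P\,TZ.
\end{equation*}
Then $W/P\in L^2$, so $W$ cannot be bounded below by a positive constant near either endpoint. Since $Z'=\kappa h+e$ and $h'=-rZ_+$, we have, in the sense of distributions,
\begin{equation*}
W'=PZ''+\kappa rPZ=Pe'-\kappa rPZ_-.
\end{equation*}
Thus $W$ is nonincreasing on $(0,\sigma)$, and hence $W\leq0$ there. Suppose that $Z(v_0)>0$ and $W(v_0)>0$ at a continuity point $v_0>\sigma$ of $W$. To the right of $v_0$, as long as $Z>0$, the function $W$ is nondecreasing and $Z/P$ is increasing. So $Z>0$ and $W\geq W(v_0)$ on all of $(v_0,1)$, which is impossible. We conclude that $W\leq0$ almost everywhere on $\{Z>0\}$, as claimed.

Now let $H=Q_h-\kappa S_h=S_e+Z_-$. By \eqref{monotone} and \eqref{pairing},
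\begin{equation*}
\int H'U\geq\int eU,\qquad\int H'h=\D(h).
\end{equation*}
Polarizing \eqref{hardy} and using \eqref{pairing} again, we get for every $Q\in H_0^1(0,1)$
\begin{equation*}
\int TQ_h\,TQ=\int Q_h'Q'-\kappa\int hQ'=\int H'Q'.
\end{equation*}
Apply Lemma \ref{dual} with $Q=\kappa S_U+tH$, where $t>0$. The claim implies that $(TQ)_+^2\geq2t\,TQ_h\,TQ-t^2(TQ_h)^2$. Hence
\begin{align*}
\kappa\D(\phi)&\geq-t^2\int(H')^2+\int(TQ)_+^2\\
&\geq-t^2\int(H')^2+2t\int H'(\kappa U+tH')-t^2\int H'(\kappa h+H')\\
&\geq2t\kappa\int eU-t^2\kappa\D(h).
\end{align*}
Optimizing in $t$ gives $\int eU\leq\sqrt{\D(\phi)\D(h)}$. If $\D(h)=0$ we are done, since $0\in\mathcal C$. Otherwise $\tilde h=\sqrt{\D(\phi)/\D(h)}\,h$ belongs to $\mathcal C$, and $\int e\tilde h=\sqrt{\D(\phi)\D(h)}$ by \eqref{EL1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sym}]
For $0\leq\sigma\leq1$ consider the closed convex sets
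\begin{align*}
\mathcal K_\sigma&=\{f\in L_0^2:\ S_f\geq0\text{ on }[0,\sigma],\ S_f\leq0\text{ on }[\sigma,1]\},\\
\mathcal G_\sigma&=\{h\in\mathcal C:\ h-U\in\mathcal K_\sigma\}.
\end{align*}
We first show that $\mathcal G_\sigma$ is nonempty for $0<\sigma<1$. The convex set $\mathcal C-\mathcal K_\sigma$ is closed. Indeed, suppose $h_j-f_j$ converges, with $h_j\in\mathcal C$ and $f_j\in\mathcal K_\sigma$. As $S_{f_j}(\sigma)=0$, the numbers $S_{h_j}(\sigma)$ are bounded. By \eqref{gap}, so is $c(h_j)$, and a subsequence of $h_j$ converges. If $U\notin\mathcal C-\mathcal K_\sigma$, the Hahn-Banach theorem therefore provides $e\in L_0^2$ with
\begin{equation*}
\int eU>\sup_{h\in\mathcal C}\int eh,\qquad\int ef\geq0\quad\text{for all }f\in\mathcal K_\sigma.
\end{equation*}
Take for $S_f$ nonnegative test functions on $(0,\sigma)$ and nonpositive test functions on $(\sigma,1)$. We see that $e$ is nonincreasing on the first interval and nondecreasing on the second. This contradicts Lemma \ref{valley}.

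Next we choose $\sigma$ so as to match the $L^2$ norms. Since $S_U\geq0$, we have $0\in\mathcal G_0$. Let $\sigma$ be the supremum of all $s\in[0,1]$ for which $\mathcal G_s$ contains an element of $L^2$ norm at most $\|U\|_2$. By compactness, there is $h_0\in\mathcal G_\sigma$ with $\|h_0\|_2\leq\|U\|_2$. There is also $h_\infty\in\mathcal G_\sigma$ with $\|h_\infty\|_2\geq\|U\|_2$. Indeed, if $\sigma=1$, then $\int(h_0-U)U\geq0$ by \eqref{monotone}, and we take $h_\infty=h_0$. If $\sigma<1$, choose a sequence $\sigma_j\in(\sigma,1)$, $j\geq1$, decreasing to $\sigma$, and $h_j\in\mathcal G_{\sigma_j}$. Then $\|h_j\|_2>\|U\|_2$. The inequality $S_{h_j}(\sigma_1)\leq S_U(\sigma_1)$ bounds $c(h_j)$, and we let $h_\infty$ be a subsequential limit.

On the segment from $h_0$ to $h_\infty$ there is $h\in\mathcal G_\sigma$ with $\|h\|_2=\|U\|_2=\|\phi\|_2$. The condition $\D(h)\leq\D(\phi)$ is now the required energy inequality.

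It remains to prove \eqref{order}, which we do by a crossing argument of Karlin-Novikoff type \cite{KN}. Let
\begin{equation*}
\eta(t)=\int(h-t)_+-\int(U-t)_+=\max_v\left(S_h(v)-tv\right)-\max_v\left(S_U(v)-tv\right).
\end{equation*}
Suppose $\eta(t_1)<0<\eta(t_2)$. Let $v_1$ maximize $S_U(v)-t_1v$, and let $v_2$ maximize $S_h(v)-t_2v$. Then $S_U(v_1)>S_h(v_1)$ and $S_h(v_2)>S_U(v_2)$, so $v_2<\sigma<v_1$. Adding the inequalities
\begin{equation*}
S_U(v_1)-t_1v_1>S_h(v_2)-t_1v_2,\qquad S_h(v_2)-t_2v_2>S_U(v_1)-t_2v_1
\end{equation*}
gives $(t_2-t_1)(v_1-v_2)>0$, so $t_1<t_2$. Thus $\eta$ can change sign only once, from negative to positive. Since $h$ and $U$ have the same mean, $2\int_{\mathbb R}\eta=\int h^2-\int U^2=0$. Consequently,
\begin{equation*}
\int(h-t)_+^2-\int(U-t)_+^2=2\int_t^\infty\eta\geq0
\end{equation*}
for every $t$, which is \eqref{order}.
\end{proof}

\section{Beckner-Sobolev inequalities and rigidity\label{BSsec}}

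We first check that the symmetrization does not decrease $\E_p$.

\begin{lemma}\label{entropy}
Let $\phi\in H^1(M)$ be nonnegative, and let $h$ be given by Theorem \ref{sym}. Then $h\geq0$, and $\E_p(\phi)\leq\E_p(h)$ for $1\leq p\leq p^*$. If equality holds for some $p>1$, then $h$ and $\phi$ are equimeasurable.
\end{lemma}

\begin{proof}
Since the first two moments agree,
\begin{equation*}
\delta(t):=\int_{\CP^m}(h-t)_+^2-\int_M(\phi-t)_+^2=\int_M(t-\phi)_+^2-\int_{\CP^m}(t-h)_+^2.
\end{equation*}
We know that $\delta\geq0$, and $t=0$ gives $h\geq0$. Let $\Phi(s)=s^p/(p-2)$ if $p\neq2$, and $\Phi(s)=s^2\ln s$ if $p=2$. In both cases $\Phi'''(s)=p(p-1)s^{p-3}$. By Taylor's formula at $s=1$, the function $\Phi$ differs on $[0,\infty)$ by a quadratic polynomial from
\begin{equation*}
\frac12\int_1^\infty(s-t)_+^2\Phi'''(t)\,dt-\frac12\int_0^1(t-s)_+^2\Phi'''(t)\,dt.
\end{equation*}
Therefore
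\begin{equation*}
\int_{\CP^m}\Phi(h)-\int_M\Phi(\phi)=\frac{p(p-1)}2\int_0^\infty t^{p-3}\delta(t)\,dt\geq0.
\end{equation*}
As $\|h\|_2=\|\phi\|_2$, this is equivalent to $\E_p(\phi)\leq\E_p(h)$. For $p>1$, equality forces $\delta\equiv0$. Differentiating twice, we see that the distribution functions agree.
\end{proof}

The inequality in Theorem \ref{main} follows at once. By \eqref{model} and the density of polynomials in $x$, the number $\lambda_{m,p}$ is the best constant in \eqref{BS} among radial functions on $\CP^m$. In particular $\Lambda_p(\CP^m)\leq\lambda_{m,p}$. Given $\phi\in H^1(M)$, apply Theorem \ref{sym} and Lemma \ref{entropy} to $|\phi|$. We obtain
\begin{equation}\label{chain}
\lambda_{m,p}\,\E_p(\phi)\leq\lambda_{m,p}\,\E_p(h)\leq\int_{\CP^m}|\nabla h|^2\leq\int_M|\nabla\phi|^2.
\end{equation}
Hence $\Lambda_p(M)\geq\lambda_{m,p}$. Since this applies to $\CP^m$ itself, \eqref{mainineq} is proved. In the same way, for $2<p\leq p^*$ and $A,B>0$, any inequality $\|\phi\|_p^2\leq A\|\nabla\phi\|_2^2+B\|\phi\|_2^2$ valid for radial functions on $\CP^m$ holds for all functions on $M$.

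For the upper bound in Proposition \ref{strict}, take the first eigenfunction $y=\frac m\kappa-x$ of $\CP^m$. Expanding in $\ep$, we have
\begin{equation*}
\E_p(1+\ep y)=\ep^2\int_{\CP^m}y^2+\frac{p-1}3\,\ep^3\int_{\CP^m}y^3+O(\ep^4),
\end{equation*}
where
\begin{equation*}
\int_{\CP^m}y^3=\frac{2m(m-1)}{(m+1)^3(m+2)(m+3)}>0.
\end{equation*}
The energy of $1+\ep y$ is $\kappa\ep^2\int_{\CP^m}y^2$. So
\begin{equation}\label{below}
\lambda_{m,p}<\kappa\qquad\text{for }1<p\leq p^*.
\end{equation}

The remaining assertions require extremal functions. Let $\omega_{2m}$ be the volume of the unit sphere $\mathbb S^{2m}$, and put
\begin{equation*}
\Lambda^*(M)=2m\left(\frac{\omega_{2m}}{\Vol(M)}\right)^{1/m}.
\end{equation*}
Aubin's theorem \cite{Au} states that an inequality
\begin{equation}\label{aubin}
\Lambda\,\E_{p^*}(\phi)\leq\int_M|\nabla\phi|^2+c_\Lambda\int_M\phi^2
\end{equation}
holds on $H^1(M)$ for every $\Lambda<\Lambda^*(M)$, and for no $\Lambda>\Lambda^*(M)$. In particular $\Lambda_{p^*}(M)\leq\Lambda^*(M)$. The next lemma is of a standard kind (compare \cite{R}).

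\begin{lemma}\label{extremal}
Let $1<p\leq p^*$, and suppose that $\lambda=\Lambda_p(M)<\kappa$. If $p=p^*$, suppose also that $\lambda<\Lambda^*(M)$. Then equality holds in \eqref{BS} for some nonconstant $u\geq0$ with $\|u\|_p=1$. Any nonnegative extremal with $\|u\|_p=1$ is of class $C^2$ and solves
\begin{equation}\label{EL}
-\Delta u=F(u):=\lambda\,\frac{u^{p-1}-u}{p-2},
\end{equation}
where $F(u)=\lambda u\ln u$ if $p=2$. This last assertion does not require the upper bounds on $\lambda$.
\end{lemma}

\begin{proof}
Take a minimizing sequence $\phi_j\geq0$ with $\|\phi_j\|_2=1$. It is bounded in $H^1$, by interpolation if $p<p^*$ and by \eqref{aubin} if $p=p^*$. For $f\geq-1$ of mean zero, Taylor's formula and the Sobolev embedding give $\E_p(1+f)=\int_Mf^2+o(\|f\|_{H^1}^2)$ as $f\to0$ in $H^1$. Since $\lambda<\kappa$, it follows from \eqref{poincare} that $\int_M|\nabla\phi_j|^2$ stays away from zero.

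Pass to a subsequence converging to $u$ weakly in $H^1$ and almost everywhere. If $p<p^*$, then $\E_p(\phi_j)\to\E_p(u)$, so $u$ is a nonconstant extremal. If $p=p^*$, put $f_j=\phi_j-u$. The Brezis-Lieb lemma \cite{BL} gives $\|\phi_j\|_p^p=\|u\|_p^p+\|f_j\|_p^p+o(1)$, hence $\|\phi_j\|_p^2\leq\|u\|_p^2+\|f_j\|_p^2+o(1)$. By \eqref{BS} and \eqref{aubin},
\begin{equation*}
\|\nabla u\|_2^2+\|\nabla f_j\|_2^2=\lambda\E_p(\phi_j)+o(1)\leq\|\nabla u\|_2^2+\frac\lambda{\Lambda^*(M)}\|\nabla f_j\|_2^2+o(1).
\end{equation*}
So $f_j\to0$ in $H^1$, and again $u$ is a nonconstant extremal.

Equation \eqref{EL} is the Euler-Lagrange equation. Its nonnegative weak solutions are bounded (see \cite{T} for $p=p^*$), and they are $C^2$ because $F$ is locally H\"older continuous.
\end{proof}

\begin{proof}[Proof of the equality case in Theorem \ref{main}]
We use the following theorem of Zhang \cite{Z}, which extends a result of Fujita \cite{F}: if $\Ric\geq\rho$ on $M$, then $\Vol(M)\leq\Vol(\CP^m)$, with equality only if $M$ is biholomorphically isometric to $\CP^m$.

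Suppose that $\Lambda_p(M)=\lambda_{m,p}$ for some $p>1$, but $\Vol(M)<\Vol(\CP^m)$. If $p=p^*$, then $\lambda_{m,p}\leq\Lambda^*(\CP^m)<\Lambda^*(M)$. So by \eqref{below}, Lemma \ref{extremal} applies in all cases and gives an extremal $u$ on $M$. Equality holds throughout \eqref{chain} for $\phi=u$. Thus $h$ is an extremal on $\CP^m$, and by Lemma \ref{entropy} it is equimeasurable with $u$. Both functions solve \eqref{EL}, and they have the same maximum $t_0>1$. Note that $F(t_0)>0$.

Let $V_\ep$ be the volume of the Euclidean ball $\{z\in\mathbb R^{2m}:F(t_0)|z|^2<4m\ep\}$. Since $h$ is radially nonincreasing, with Hessian $-\frac{F(t_0)}{2m}g$ at $o$, we have
\begin{equation*}
\Vol\{h>t_0-\ep\}=(1+o(1))V_\ep\qquad\text{as }\ep\to0.
\end{equation*}
At a maximum point of $u$, the form $-\nabla^2u$ is nonnegative with trace $F(t_0)$, so its determinant is at most $(F(t_0)/2m)^{2m}$. Hence
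\begin{equation*}
\Vol\{u>t_0-\ep\}\geq(1+o(1))V_\ep.
\end{equation*}
These two sets have the same normalized measure. Therefore $\Vol(M)\geq\Vol(\CP^m)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strict}]
The upper bound is \eqref{below}. For the lower bound we examine the equality case in the identity behind Theorem \ref{old}, with the parameters used in \cite{CWW}. Write $A=A_{m,p}$ and $\lambda=\lambda_{m,p}$, and suppose that $A\lambda\leq\kappa$. If $p=p^*$, then $\kappa/A=\frac{2m\rho}{2m-1}<\Lambda^*(\CP^m)$ by Bishop's volume comparison theorem, since $\CP^m$ is not a round sphere. So in all cases Lemma \ref{extremal} and \eqref{chain} give a nonconstant, radially nonincreasing solution $u\geq0$ of \eqref{EL} on $\CP^m$.

Let $k\in(0,1]$ be the smaller root of
\begin{equation}\label{k}
(m-1)(p-1)(1+k)^2=4\kappa k.
\end{equation}
Then $A=1+\frac{m-1}mk$. Put
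\begin{equation*}
s=-\frac{p-1}\kappa,\qquad a=\frac{sm(1+k)}{2k},\qquad b=\frac{s(1+mA)}2.
\end{equation*}
On $\{u>0\}$ let $E$ be the trace-free part of $u_{i\bar j}+au_iu_{\bar j}/u$, and let
\begin{equation*}
V=u^s\left(X+kY+mAs\frac wu\nabla u-(A-1)F\nabla u\right).
\end{equation*}
Completing the squares in \eqref{general}, we obtain
\begin{align*}
u^{-s}\dv V\geq{}&\left|u_{ij}+b\frac{u_iu_j}u\right|^2+k|E|^2+\left(\kappa-AF'+A(p-1)\frac Fu\right)w\\
&+\left(mAs(s-1)-b^2-(A-1)a^2\right)\frac{w^2}{u^2}.
\end{align*}
The coefficient of $w$ is $\kappa-A\lambda\geq0$. The coefficient of $w^2/u^2$ is
\begin{equation*}
s^2mA\left(\frac\kappa{p-1}-\frac{(m-1)(1+k)^2}{4k}\right),
\end{equation*}
which vanishes by \eqref{k}.

We integrate over $\{u>0\}$. If $u$ has no zeros there is no boundary term, and this is so for $p>2$ by the strong maximum principle. Suppose that $p\leq2$ and that $u$ vanishes somewhere. Since $u$ is nonnegative and $C^2$, we have $w\leq cu$, and hence $|V|\leq cu^s|\nabla u|$. The flux of $V$ through a regular level set $\{u=\ep\}$ is then bounded in absolute value by
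\begin{equation*}
c\ep^s\int_{\{u=\ep\}}|\nabla u|=c\ep^s\int_{\{u<\ep\}}\Delta u\leq c\ep^{s+p-1}|\ln\ep|,
\end{equation*}
which tends to zero. In either case, both squares vanish on $\{u>0\}$.

View $u$ as a function of $x$. By \eqref{model}, and since $m\geq2$, we get
\begin{equation*}
u''+b\frac{(u')^2}u=0,\qquad u''-\frac{u'}{1-x}+a\frac{(u')^2}u=0
\end{equation*}
on the interval where $u>0$. As $u$ is nonconstant, the first equation shows that $u'$ has no zeros there. Subtracting the equations gives $(a-b)u'/u=1/(1-x)$. Hence $u=c(1-x)^\gamma$ on $[0,1]$ for some $c,\gamma>0$, and by \eqref{model}
\begin{equation*}
-\Delta u=\gamma(\gamma+m)u-\gamma^2c^{1/\gamma}u^{1-1/\gamma}.
\end{equation*}
This agrees with \eqref{EL} only if $p=2-1/\gamma$ and $\lambda=m+\gamma$. But then $p>1$ forces $\gamma>1$ and $\lambda>\kappa$, contrary to \eqref{below}.
\end{proof}

\end{document}
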